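# The glassy phase of the spectral edge of sparse non-Hermitian random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We locate the spectral edge of an $n\times n$ matrix with i.i.d. entries, each equal to a complex weight $\xi$ with probability $d/n$ and to zero otherwise, for fixed $d>1$. The number of eigenvalues of modulus greater than $r$ stays bounded if $r>r_*$ and diverges if $r<r_*$, where $r_*=\inf_{0<p\le2}(d\,\mathbb E|\xi|^p)^{1/p}$. The law of $\xi$ needs only a finite moment of some positive order. The variance formula $(d\,\mathbb E|\xi|^2)^{1/2}$ therefore fails in a glassy phase, where the edge is set by the heaviest paths of the underlying graph. We also identify all outliers and the limit law of the spectral radius. In particular, the modulus of the second eigenvalue of the directed Erdős–Rényi graph converges in probability to $\sqrt d$.

## 1 Introduction

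The eigenvalues of largest modulus decide whether a linear system on a random network is stable, and whether a planted signal can be separated from noise. For dense matrices with centred i.i.d. entries of finite variance, their location is known. The circular law of Tao and Vu [16] gives a lower bound on the spectral radius, and Bordenave, Chafaï and García-Zelada [3] proved the matching upper bound by studying $\det(I-zA)$ as a random analytic function.

Less is known when each row has a bounded number of non-zero entries on average. For the directed Erdős–Rényi graph of mean degree $d>1$, Coste [7] showed that all eigenvalues except the Perron eigenvalue have modulus at most $\sqrt d+o(1)$. Upper bounds for bounded weights, in terms of their second moment and their supremum, appear in Bordenave, Coste and Nadakuditi [4] and in Coste and Stephan [8]. Sah, Sahasrabudhe and Sawhney [15] proved that the empirical spectral measure of the unweighted graph converges, but their theorem does not locate the edge of the limit. We know of no lower bound matching these upper bounds. The analogous lower bound for non-backtracking matrices was conjectured by Bordenave, Lelarge and Massoulié [5].

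For weights $\xi$, the cavity method predicts that the edge is the circle of radius $(d\,\mathbb E|\xi|^2)^{1/2}$; see Neri and Metz [14] and the review [13]. This prediction rests on a second moment, and the theory of partition functions with complex weights suggests caution. Derrida, Evans and Speer [9] found that a sum of complex weights over the paths of a tree is governed by its mean, by its variance, or by its largest terms. Cook and Derrida [6] related such sums to products of independent sparse matrices. Hartung and Klimovsky [11] analysed the third, glassy, regime for branching Brownian motion with arbitrarily correlated moduli and phases. They remove the rare paths that inflate the second moment, and then show that cancellation makes all but the extremal paths negligible.

In this article, we apply that idea to eigenvalues. The coefficients of $\det(I-zA)$ and the entries of $(I-zA)^{-1}$ are complex partition functions over paths. We show that the edge is determined by a *truncated* second moment of these paths. This gives matching upper and lower bounds for every weight law with a finite moment, and shows exactly when the variance formula is correct.

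### 1.1 Sparse matrices with complex weights

Fix $d>1$ and a complex random variable $\xi$ such that $\mathbb P(\xi=0)=0$ and $\mathbb E|\xi|^p<\infty$ for some $p>0$. For $n>d$, let
$$A_n=(b_{ij}\xi_{ij})_{i,j\le n},$$
where the $b_{ij}$ are Bernoulli$(d/n)$, the $\xi_{ij}$ are copies of $\xi$, and all these variables are independent. If $b_{ij}=1$, we say that there is an edge $i\to j$ of weight $\xi_{ij}$. Order the eigenvalues so that $|\lambda_1|\ge\dots\ge|\lambda_n|$.

For a square matrix $M$, let $N(M,r)$ be the number of eigenvalues of modulus greater than $r$, counted with multiplicity. Put
$$N_n(r)=N(A_n,r),\qquad Q_n(z)=\det(I-zA_n)=\sum_{k=0}^nc_{n,k}z^k .$$
Thus $N_n(r)$ is the number of zeros of $Q_n$ in $\{|z|<1/r\}$. Define
$$r(p)=\big(d\,\mathbb E|\xi|^p\big)^{1/p},\qquad r_*=\inf_{0<p\le 2}r(p). \tag{1.1}$$
Since $d>1$, we have $r(p)\to\infty$ as $p\downarrow0$, and hence $0<r_*<\infty$.

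### 1.2 The limiting outliers

Let $\mathcal C$ be a random collection of "cycles". Independently for each $k\ge1$, it contains a Poisson$(d^k/k)$ number of cycles $c$ of length $|c|=k$. Each carries an independent weight $w_c$ distributed as a product $\xi_1\cdots\xi_k$ of independent copies of $\xi$.

We say that *the mean is visible* if $r_*=\inf_{1<p\le2}r(p)$. In that case $\mu=d\,\mathbb E\xi$ is well defined. Let $\mathcal Z$ be the point process on $\{|\lambda|>r_*\}$ formed by:

* the solutions of $\lambda^{|c|}=w_c$, $c\in\mathcal C$, that lie in this region;
* the point $\mu$, if the mean is visible and $|\mu|>r_*$.

By Markov's inequality, $\mathcal Z$ has finitely many points in $\{|\lambda|>r\}$ for each $r>r_*$. Set $r_0=\max(r_*,|\mu|)$ if the mean is visible, and $r_0=r_*$ otherwise.

### 1.3 Main results

**Theorem 1.1 (The spectral edge).** *If $r>r_*$, then $\sup_n\mathbb EN_n(r)<\infty$. If $0<r<r_*$, then $N_n(r)\to\infty$ in probability.*

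**Theorem 1.2 (Outliers and spectral radius).** *The eigenvalues of $A_n$ in $\{|\lambda|>r_*\}$ converge in law to $\mathcal Z$, for the vague topology on $\{r_*<|\lambda|\le\infty\}$. For fixed $k$, $|\lambda_k|$ converges in law to the $k$-th largest modulus in $\mathcal Z$, understood as $r_*$ if $\mathcal Z$ has fewer than $k$ points. In particular, at continuity points $t$ of the right-hand side,*
$$\lim_{n\to\infty}\mathbb P(|\lambda_1|\le t)=\mathbf 1_{\{t\ge r_0\}}\exp\Big(-\sum_{k\ge1}\frac{d^k}{k}\,\mathbb P\big(|\xi_1\cdots\xi_k|>t^k\big)\Big).$$

For $\xi\equiv1$, we have $r_*=\sqrt d$ and $\mathcal Z=\{d\}$. This gives the following.

**Corollary 1.3 (Directed Erdős–Rényi graph).** *If $\xi\equiv1$, then $|\lambda_k|\to\sqrt d$ in probability for every fixed $k\ge2$.*

For weights with uniform phases, the eigenvalues near the edge form a positive fraction of the spectrum.

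**Theorem 1.4 (The edge of the bulk).** *Suppose that the law of $\xi$ is invariant under rotations. Then, for $0<r<r_*$,*
$$\lim_{c\downarrow0}\limsup_{n\to\infty}\mathbb P\big(N_n(r)\le cn\big)=0 .$$
*Hence, for every subsequential limit in law of the empirical spectral measure, the smallest centred closed disc containing the support almost surely has radius $r_*$.*

**Remark 1.5 (The glassy phase).** Suppose that $\mathbb E|\xi|^2<\infty$, and let $X=|\xi|^2/\mathbb E|\xi|^2$. The function $\psi(p)=\log(d\,\mathbb E|\xi|^p)$ is convex. So $p\psi'(p)-\psi(p)$ is non-decreasing, and it tends to $\mathbb E[X\log X]-\log d$ as $p\uparrow2$. Consequently,
$$r_*=(d\,\mathbb E|\xi|^2)^{1/2}\quad\Longleftrightarrow\quad \mathbb E[X\log X]\le\log d .$$
Otherwise $r_*$ is strictly smaller, and $\log r_*$ is the speed of the maximum of the branching random walk with steps $\log|\xi|$.

The glassy phase occurs even for centred Gaussian weights. With $\gamma$ Euler's constant, it is the range $1<d<e^{1-\gamma}\approx1.53$ in the circular complex case and $1<d<e^{2-\gamma}/2\approx2.07$ in the real case. Note also that $r_*$ is finite for weights of infinite variance.

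**Remark 1.6 (The three phases).** Take $d=e$ and $\xi=e^{\sigma x+i\tau y}$, where $x,y$ are jointly Gaussian standard variables with any correlation. Then
$$\log r_0=\begin{cases}\sqrt2|\sigma|, & 2\sigma^2\ge1,\ |\sigma|+|\tau|\ge\sqrt2,\\ \frac12+\sigma^2, & 2\sigma^2\le1,\ \sigma^2+\tau^2\ge1,\\ 1+\frac12(\sigma^2-\tau^2), & \text{otherwise.}\end{cases}$$
This is the free energy of the complex random energy model discussed in [11].

**Remark 1.7 (Methods).** The route from coefficient bounds to outliers is that of [3, 7]. Our contribution there is the $L^p$ bound, which reaches the radius $r_*$. The lower bound combines a cavity argument with Montel's theorem and needs no estimate on small singular values. The principle that growth of path sums on a tree forces resonances also underlies the work of Aizenman and Warzel [1] on the Anderson model.

We do not prove the following statement.

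**Conjecture 1.8.** *Theorem 1.4 holds without rotation invariance.*

**Organization of the rest of the paper.** Section 2 states two estimates, one for the coefficients of $Q_n$ and one for the resolvent, and derives the theorems from them. These estimates are proved in Sections 3 and 4. Appendix A contains the proofs of two auxiliary lemmas.

## 2 Convergence of the outer spectrum

The first estimate says that cancellation makes $c_{n,k}$ as small as the best moment of order $p\le2$ allows.

**Proposition 2.1.** *For all $0<p\le2$ and $1\le k\le n$,*
$$\mathbb E|c_{n,k}|^p\le(1+2d)\,(d\,\mathbb E|\xi|^p)^k .$$

Write $G^M(z)=(I-zM)^{-1}$, and let $\Phi(M,z,\eta)$ be the proportion of entries of $G^M(z)$ whose modulus exceeds $\eta$. Call $z$ *generic* if $Q_n(z)\neq0$ almost surely for all $n$. Since $Q_n$ has at most $n$ zeros, all but countably many $z$ are generic.

The second estimate says that the resolvent entries cannot almost all be small once $|z|>1/r_*$.

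**Proposition 2.2.** *If $z$ is generic and $|z|r_*>1$, then*
$$\lim_{\eta\downarrow0}\limsup_{n\to\infty}\mathbb P\big(\Phi(A_n,z,\eta)\le\eta\big)=0 .$$

We also need to modify the graph locally. Let $B_{n,s}$ be the upper-left $(n-s)\times(n-s)$ block of $A_n$. For generic $z$, $I-zB_{n,s}$ is almost surely invertible, because the law of $B_{n,s}\oplus0$ is absolutely continuous with respect to that of $A_n$.

Let $H$ be a fixed finite forest with directed edges. Some of its vertices are called *anchors*, and the remaining $s$ are called *new*. To *insert* $H$ into $B_{n,s}$, identify the anchors with distinct uniformly chosen vertices, add the new vertices, and add the edges of $H$ with fresh independent weights. An *occurrence* of $H$ in $A_n$ is an injective map of its vertices that sends edges to edges, such that the images of the new vertices meet no other edges.

**Lemma 2.3.** *Insert $H$ into $B_{n,s}$ and relabel the vertices uniformly at random. The resulting matrix, together with the inserted copy of $H$, is at total variation distance $o(1)$ from $A_n$ together with a uniformly chosen occurrence of $H$.*

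The last ingredient is deterministic.

**Lemma 2.4.** *Fix $0<r<r'$, integers $K\ge0$ and $m\ge3$, and numbers $\Lambda\ge1$ and $\rho_0,\varepsilon>0$. Put $D=\{|z|<1/r\}$. There is $\eta>0$ with the following property.*

*Let $Q,R$ be polynomials with $Q(0)=1$, and with $|Q|\le\Lambda$ and $|R|\le\eta$ on $\{|z|\le\rho_0\}$. Let $\varphi_i(z)=w_iz^i$ with $\Lambda^{-1}\le|w_i|\le\Lambda$, for $1\le i\le m$. Suppose that at least three of the polynomials $Q-\varphi_iR$ have at most $K$ zeros in $D$. Then $Q$ has at most $K$ zeros in $\{|z|<1/r'\}$, and*
$$\int_D\min(1,|R/Q|)\,\mathrm d^2z\le\varepsilon .$$

We now derive the theorems.

*Proof of Theorem 1.1.* **Upper bound.** Let $\rho<1/r_*$, and choose $p\le 2$ with $\rho\,r(p)<1$. Sum the bounds of Proposition 2.1, using subadditivity if $p\le1$ and Minkowski's inequality if $p>1$. This gives
$$\sup_n\mathbb E\max_{|z|\le\rho}|Q_n(z)|^p<\infty . \tag{2.1}$$
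If $1/r<\rho$, Jensen's formula gives $N_n(r)\log(\rho r)\le\log\max_{|z|=\rho}|Q_n(z)|$. The first assertion follows.

**Lower bound.** Suppose that the second assertion fails. Then there are $K$, $r_1<r_*$ and a subsequence along which $\mathbb P(N_n(r_1)\le K)$ is bounded away from zero. By Helly's theorem, we may assume that
$$\mathbb P(N_n(r)\le K)\to\phi(r)\quad\text{for all }r>0,$$
where $\phi$ is non-decreasing. Fix a continuity point $r\in(r_1,r_*)$ of $\phi$. Then $\phi(r)>0$. With $D=\{|z|<1/r\}$, we claim that
$$\mathbb E\Big[\mathbf 1_{\{N_n(r)\le K\}}\,\frac1{n^2}\sum_{x,y}\int_D\min\big(1,|G^{A_n}_{xy}(z)|\big)\,\mathrm d^2z\Big]\longrightarrow0 . \tag{2.2}$$

Fix $r'>r$, $m\ge3$ and $\varepsilon>0$. Let $B=B_{n,m}$, and let $x\ne y$ be uniformly chosen vertices of $B$. For $1\le i\le m$, form $A^{(i)}$ by adding to $B$ a path of $i$ edges from $y$ to $x$ through $i-1$ new vertices, together with $m-i+1$ isolated vertices. Let $w_i$ be the product of the weights on this path. Put
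$$Q=\det(I-zB),\qquad R=Q\,G^B_{xy}.$$
Both are polynomials in $z$. Eliminating the new vertices and applying the determinant formula for a rank-one perturbation, we get
$$\det(I-zA^{(i)})=Q-w_iz^iR . \tag{2.3}$$

Choose $p\le1$ and $\rho_0>0$ with $\rho_0\,r(p)<1$. The coefficient of $z^k$ in $Q$ is a signed sum of at most $n^k$ products of $k$ distinct entries. The coefficient of $z^k$ in the cofactor $R$ is a signed sum of at most $kn^{k-1}$ such products. By subadditivity,
$$\mathbb E\max_{|z|\le\rho_0}|Q|^p=O(1),\qquad \mathbb E\max_{|z|\le\rho_0}|R|^p=O(1/n).$$
We can therefore choose $\Lambda$ so that the bounds on $Q$, $R$ and the $w_i$ required in Lemma 2.4 hold outside an event of probability $1/m+o(1)$.

Consider the events
$$E_i=\{N(A^{(i)},r)\le K\},\qquad E'=\{N(B,r')\le K\},\qquad E''=\Big\{\int_D\min(1,|G^B_{xy}|)\,\mathrm d^2z\le\varepsilon\Big\}.$$
Lemma 2.3, applied to $A^{(i)}$ and to $B\oplus0$, gives $\mathbb P(E_i)\to\phi(r)$ and $\mathbb P(E')\to\phi(r')$. Moreover,
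$$\sum_{i=1}^m\mathbb P(E_i)\le2+m\,\mathbb P(\text{at least three of the }E_i\text{ occur}).$$
By (2.3) and Lemma 2.4, it follows that $\mathbb P(E'\cap E'')\ge\phi(r)-3/m-o(1)$. Hence
$$\mathbb P(E'\setminus E'')\le\phi(r')-\phi(r)+3/m+o(1).$$

Now $\{N(B,r)\le K\}\subset E'$. Also, $B\oplus0$ has the same non-zero eigenvalues as $B$, and its resolvent is $G^B\oplus I$. By Lemma 2.3 again, the upper limit of the left-hand side of (2.2) is at most
$$\varepsilon+|D|\big(\phi(r')-\phi(r)+3/m\big).$$
Letting $\varepsilon\downarrow0$, $m\to\infty$ and $r'\downarrow r$ proves (2.2).

By Fubini's theorem, we can pass to a further subsequence and choose a generic $z$ with $1/r_*<|z|<1/r$ such that
$$\mathbb E\Big[\mathbf 1_{\{N_n(r)\le K\}}\,n^{-2}\sum_{x,y}\min\big(1,|G^{A_n}_{xy}(z)|\big)\Big]\to0 .$$
Markov's inequality then gives $\mathbb P(\Phi(A_n,z,\eta)\le\eta)\ge\phi(r)-o(1)$ for every $\eta>0$. This contradicts Proposition 2.2. ∎

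*Proof of Theorem 1.2.* Fix $k$. We use a standard consequence of the method of factorial moments (compare [7]). With probability tending to one, the directed cycles of length at most $k$ are vertex-disjoint, and their numbers converge jointly to independent Poisson variables with means $d^j/j$, $j\le k$.

When these cycles are disjoint, their weights are independent, and $Q_n$ agrees up to order $z^k$ with the product of $1-w_cz^{|c|}$ over these cycles. Together with (2.1), this shows that $Q_n$ converges in law, locally uniformly on $\{|z|<1/r_*\}$. The limit $Q_\infty$ has as its Taylor series the formal product $\prod_{c\in\mathcal C}(1-w_cz^{|c|})$.

It remains to find the zeros of $Q_\infty$. Let $\rho<1/r_*$, and choose $p\le 2$ with $\rho\,r(p)<1$. We can take $p>1$ if the mean is visible, and $p\le1$ otherwise. In both cases,
$$\mathbb E\sum_{c\in\mathcal C}\big(|w_c|\rho^{|c|}\big)^p=\sum_{k\ge1}\frac{(\rho\,r(p))^{pk}}k<\infty . \tag{2.4}$$
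If $p\le1$, the product converges absolutely on $\{|z|\le\rho\}$, and its zeros are those of its factors.

If $p>1$, put $Y_k=\sum_{|c|=k}w_c$, so that $\mathbb EY_k=\mu^k/k$. The von Bahr–Esseen inequality [17], applied to this compound Poisson sum, gives $\mathbb E|Y_k-\mu^k/k|^p\le C\,r(p)^{pk}$. As formal power series,
$$Q_\infty(z)=(1-\mu z)\,\exp\Big(-\sum_{k\ge1}\big(Y_k-\tfrac{\mu^k}k\big)z^k\Big)\prod_{c\in\mathcal C}\big(1-w_cz^{|c|}\big)e^{w_cz^{|c|}} .$$
The series in the exponent converges absolutely on $\{|z|\le\rho\}$. So does the product, by (2.4) and $p\le2$.

In both cases, the reciprocals of the zeros of $Q_\infty$ form the process $\mathcal Z$. Hurwitz's theorem gives the convergence of the point processes. The statement about $|\lambda_k|$ follows from this and from Theorem 1.1, which gives $\mathbb P(|\lambda_k|>r)\to1$ for $r<r_*$. The formula for the spectral radius is a void probability of $\mathcal C$. ∎

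*Proof of Theorem 1.4.* Given the edges and the moduli of the weights, $Q_n(z)$ is a trigonometric polynomial in the phases with mean one. Thus every $z$ is generic. Fix $z$ with $|z|=1/r$.

**Step 1: large entries.** We show that, for every $T>0$,
$$\lim_{c\downarrow0}\limsup_{n\to\infty}\mathbb P\big(\Phi(A_n,z,T)\le c\big)=0. \tag{2.5}$$
Let $\delta>0$ and $B=B_{n,1}$. By Proposition 2.2 and Lemma 2.3, there is $\eta>0$ such that $\Phi(B,z,\eta)>\eta/2$ with probability at least $1-2\delta$, for large $n$. On this event, at least a proportion $\eta/4$ of the columns of $G^B$ are *heavy*, meaning that at least a proportion $\eta/4$ of their entries exceed $\eta$ in modulus.

Insert a new vertex $v$ with edges to $m$ anchors $y_1,\dots,y_m$. The $(v,x)$ entry of the new resolvent is
$$z\sum_{i=1}^m\xi_iG^B_{y_ix}.$$
If column $x$ is heavy, the number of summands whose modulus exceeds a suitable fixed positive constant tends to infinity in probability with $m$, uniformly in the column. The summands have independent symmetric signs. By the Littlewood–Offord inequality [10], we can therefore fix $m$ so that the entry has modulus at most $T$ with probability at most $\delta$. Thus, with probability at least $1-4\delta$, row $v$ has at least $\eta n/10$ entries of modulus greater than $T$.

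By Lemma 2.3, the same holds with probability at least $1-5\delta$ for a uniformly chosen vertex of $A_n$ with in-degree $0$ and out-degree $m$. So with probability at least $1-10\delta$, it holds for at least half of these vertices. Their number, divided by $n$, converges in probability to a positive constant. This proves (2.5).

**Step 2: adding the edges one at a time.** Give each position of the matrix an independent label, uniform on $[0,n]$. Let $A(t)$ contain the weights at the positions with label at most $t$. Then $A(t)$ is the model with parameter $t$, and $A(d)=A_n$. When an edge $y\to x$ of weight $\xi$ appears at time $t$, the determinant $\det(I-zA(t))$ is multiplied by $1-z\xi G^{A(t-)}_{xy}(z)$.

For $\theta$ uniform on $[0,2\pi]$, the variable $\log|1-e^{i\theta}w|$ has mean $\log_+|w|$ and variance bounded uniformly in $w$. Therefore
$$\log|Q_n(z)|=\Gamma(z)+M(z),\qquad \mathbb EM(z)^2\le Cdn, \tag{2.6}$$
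where $\Gamma(z)\ge0$ is the sum of $\log_+|z\xi G^{A(t-)}_{xy}(z)|$ over the arrivals, and $M(z)$ is a sum of martingale differences.

Choose $T$ with $\mathbb P(|z\xi|T\ge2)\ge1/2$. Let $J$ count the arrivals for which $|z\xi G^{A(t-)}_{xy}(z)|\ge2$, so that $\Gamma(z)\ge J\log2$. Each absent edge appears at rate $1/(n-t)$. Hence the compensator of $J$ is at least
$$\frac n2\int_0^d\Phi(A(t),z,T)\,\mathrm dt-O_{\mathbb P}(1).$$
The difference between $J$ and its compensator has second moment at most $dn$.

The radius (1.1) is continuous in the parameter $d>1$, so (2.5) applies to $A(t)$ for all $t$ in an interval $(d',d)$. By Fubini's theorem and Fatou's lemma,
$$\lim_{c\downarrow0}\limsup_{n\to\infty}\mathbb P(\Gamma(z)\le cn)=0 .$$
The law of $\Gamma(z)$ depends only on $|z|$, so the same holds for the average of $\Gamma$ over the circle $|z|=1/r$. By (2.6) and Jensen's formula, it also holds for $\sum_j\log_+(|\lambda_j|/r)$.

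Finally, for $r_2>r_*$,
$$\sum_j\log_+\frac{|\lambda_j|}r\le N_n(r)\log\frac{r_2}r+\log\max_{|z|=1/r_2}|Q_n(z)| .$$
The last term is tight by (2.1). This proves the first assertion. The second follows from it and Theorem 1.1. ∎

## 3 Proof of Proposition 2.1

We have $c_{n,k}=(-1)^k\sum_{|I|=k}\det (A_n)_{II}$. This is a signed sum of $\binom nkk!\le n^k$ products of $k$ distinct entries. We distinguish three cases:
$$\textbf{(a)}\ \ p\le1;\qquad\textbf{(b)}\ \ p=2;\qquad\textbf{(c)}\ \ 1<p<2 .$$
In this section, $\xi$ may have an atom at zero. We put $\mathfrak m=d\,\mathbb E|\xi|^p$ and assume that it is finite.

**Case (a).** Subadditivity gives $\mathbb E|c_{n,k}|^p\le n^k(\mathfrak m/n)^k=\mathfrak m^k$.

**Case (b).** Write $A_n=\bar A+(\mu/n)\mathbf 1\mathbf 1^{\mathsf T}$, where $\mu=d\,\mathbb E\xi$. The entries of $\bar A$ are independent and centred, with variance at most $\mathfrak m/n$. Also $|\mu|^2\le d\mathfrak m$. Since the perturbation has rank one,
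$$\det(A_n)_{II}=\det\bar A_{II}+\frac\mu n\sum_{i,j\in I}\operatorname{cof}_{ij}(\bar A_{II}).$$
Distinct monomials in the entries of $\bar A$ are orthogonal. After summing over $I$, they fall into three disjoint classes.

* The determinants give at most $n^k$ monomials of degree $k$, with coefficients $\pm1$. They contribute at most $\mathfrak m^k$ to the second moment.
* The cofactors with $i\ne j$ give monomials of degree $k-1$, made of a path from $j$ to $i$ and disjoint cycles. Such a monomial determines $I$, $i$ and $j$. There are at most $kn^k$ of them, with coefficients $\pm\mu/n$. They contribute at most $(k/n)|\mu|^2\mathfrak m^{k-1}$.
* The cofactors with $i=j$ give at most $n^{k-1}$ monomials made of disjoint cycles on $k-1$ vertices. Each arises from $n-k+1$ choices of $i$, so its coefficient has modulus at most $|\mu|$. They contribute at most $|\mu|^2\mathfrak m^{k-1}$.

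The total is at most $(1+2d)\mathfrak m^k$.

**Case (c).** Here we interpolate between the first and second moments, which replaces a splitting into extremal and non-extremal paths. By truncation and Fatou's lemma, we may assume that $\log|\xi|$ is bounded on $\{\xi\ne0\}$.

For $0\le\operatorname{Re}\zeta\le1$, let $F(\zeta)$ be the coefficient $c_{n,k}$ computed after replacing each non-zero weight by
$$\xi_{ij}^{(\zeta)}=\frac{\xi_{ij}}{|\xi_{ij}|}\,|\xi_{ij}|^{p(1-\zeta/2)} .$$
The function $F$ is analytic and bounded on the strip, uniformly over the probability space. We have $|\xi^{(\zeta)}|=|\xi|^p$ when $\operatorname{Re}\zeta=0$, and $|\xi^{(\zeta)}|^2=|\xi|^p$ when $\operatorname{Re}\zeta=1$. Cases (a) and (b) give, for real $t$,
$$\|F(it)\|_{L^1}\le\mathfrak m^k,\qquad\|F(1+it)\|_{L^2}\le(1+2d)^{1/2}\mathfrak m^{k/2}.$$
Let $\theta=2-2/p$, so that $F(\theta)=c_{n,k}$ and $1/p=(1-\theta)+\theta/2$. Complex interpolation between $L^1$ and $L^2$ gives
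$$\|c_{n,k}\|_{L^p}\le\sup_t\|F(it)\|_{L^1}^{1-\theta}\,\sup_t\|F(1+it)\|_{L^2}^{\theta}\le(1+2d)^{\theta/2}\mathfrak m^{k/p}.$$
Since $p\theta/2=p-1\le1$, this completes the proof. ∎

## 4 Proof of Proposition 2.2

**Short outline of the proof.** Let $u=G^{A_n}(z)\mathbf 1$. If almost all resolvent entries are small, the neighbourhood of a vertex $o$ has almost no effect on the rest of the graph. Then $u_o$ is close to a complex partition function on a Galton–Watson tree, with independent boundary values sampled from the other coordinates. When $|z|r_*>1$, the truncated second moment of this partition function diverges. So, with probability bounded below, $|u_o|$ exceeds almost all other coordinates of $u$. This is incompatible with exchangeability.

Put $\chi(w)=\min(1,|w|^2)$, and note that $\chi(ww')\ge\chi(w)\chi(w')$. Consider a Galton–Watson tree with Poisson$(d)$ offspring and independent copies of $\xi$ on its edges. For a vertex $v$, let $|v|$ be its depth, and let $W_v$ be the product of the factors $z\xi_e$ along the path from the root to $v$.

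**Lemma 4.1.** *If $|z|r_*>1$, there is $\theta>0$ such that, for every $L$, some $k\ge1$ satisfies*
$$\mathbb P\Big(\sum_{|v|=k}\chi(W_v)\ge L\Big)\ge\theta .$$

*Proof.* We have $d\,\mathbb E|z\xi|^p>1$ for all $p\in[0,2]$. Let $\nu$ be $d$ times the law of $\log|z\xi|$, restricted to $[-M,M]$. By monotone convergence and compactness of $[0,2]$, we can choose $M$ so that
$$\psi(p):=\log\int e^{pt}\,\nu(\mathrm dt)>0\quad\text{for all }p\in[0,2].$$
Let $p_0$ minimize $\psi$ on $[0,2]$, and let $S_k$ be a random walk with step law $e^{p_0t-\psi(p_0)}\nu(\mathrm dt)$. Then
$$\mathbb E\sum_{|v|=k}\chi(W_v)\ge e^{k\psi(p_0)}\,\mathbb E\exp\big(-p_0S_k^+-(2-p_0)S_k^-\big).$$
The drift $\psi'(p_0)$ is zero if $0<p_0<2$, non-negative if $p_0=0$, and non-positive if $p_0=2$. In each case, $\mathbb E[p_0S_k^++(2-p_0)S_k^-]=O(\sqrt k)$. By Jensen's inequality, the right-hand side exceeds one for some $k=k_0$.

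We now use an embedded branching process, as in Biggins [2]. Retain the root. Retain each descendant $v'$ lying $k_0$ generations below a retained vertex $v$ independently, with probability $\chi(W_{v'}/W_v)$. The numbers $Z_j$ of retained vertices at depth $jk_0$ form a supercritical Galton–Watson process. Let $2\theta>0$ be its survival probability.

Given the weighted tree, the expectation of $Z_j$ is at most $Y_j:=\sum_{|v|=jk_0}\chi(W_v)$. Hence
$$\mathbb P(Z_j\ge L')\le\mathbb P(Y_j\ge L)+L/L'.$$
The left-hand side tends to $2\theta$ as $j\to\infty$. Taking $L'=2L/\theta$ and $j$ large proves the lemma. ∎

**Lemma 4.2.** *There are absolute constants $K_1,c_1>0$ with the following property. Let $(X_i)$ be a Poisson process on $\mathbb C$ with finite intensity $\Pi$, let $a\in\mathbb C$, and let $t>0$ satisfy $\int\chi(w/t)\,\Pi(\mathrm dw)\ge K_1$. Then*
$$\mathbb P\Big(\Big|a+\sum_iX_i\Big|\ge\tfrac14\max\big(t,\max_i|X_i|\big)\Big)\ge c_1 .$$

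*Proof.* By increasing $t$, we may assume that the integral equals $K_1$. Write $K_1=V+\kappa$, where
$$V=t^{-2}\int_{|w|\le t}|w|^2\,\Pi(\mathrm dw),\qquad \kappa=\Pi(|w|>t).$$
Put $Y=a+\sum_{|X_i|\le t}X_i$. Either the real or the imaginary part of $Y$ has variance at least $Vt^2/2$, and its jumps are bounded by $t$. By the Lindeberg central limit theorem, there is an absolute constant $V_0$ such that $V\ge V_0$ implies $\mathbb P(|Y|\ge t/4)\ge1/2$. Set $K_1=V_0+1$.

The points of modulus greater than $t$ are independent of $Y$, and their number is Poisson$(\kappa)$.

If $\mathbb P(|Y|\ge t/4)\ge1/2$, we require that $|Y|\ge t/4$ and that there is no such point. This has probability at least $e^{-K_1}/2$.

Otherwise $V<V_0$, so $\kappa\ge1$. We then require that $|Y|<t/4$ and that there is exactly one such point $X$. In this case $|Y+X|\ge\frac34|X|$, and the probability is again at least $e^{-K_1}/2$. ∎

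*Proof of Proposition 2.2.* Write $\pi_n(\eta)=\mathbb P(\Phi(A_n,z,\eta)\le\eta)$, and fix $0<\delta<e^{-d}$. Let $k$ be given by Lemma 4.1 for
$$L=\frac{K_1}{d\,\delta\,\mathbb E\chi(z\xi/16)} .$$
The constants $\theta$ and $c_1$ do not depend on $\delta$.

**Step 1: removing a neighbourhood.** Explore the outgoing edges from the vertex $o=1$ until depth $k$, and let $S$ be the set of vertices reached. The exploration reveals only the rows of the vertices at depth less than $k$. By Poisson approximation, the matrix has the following description, up to an error $o(1)$ in total variation.

* The graph on $S$ is the weighted Galton–Watson tree $\mathcal T$, cut at depth $k$.
* Given $\mathcal T$, the block $B$ on $S^c$ is distributed as $B_{n,|S|}$.
* Each vertex at depth $k$ sends a Poisson$(d)$ number of *outgoing* edges to $S^c$, and each vertex of $S$ receives a Poisson$(d)$ number of *incoming* edges from $S^c$. Their endpoints in $S^c$ are uniform and their weights are copies of $\xi$. Given $\mathcal T$, all these choices are independent of each other and of $B$.

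Abbreviate $A=A_n$, and define
$$u=G^A(z)\mathbf 1,\qquad \bar u=G^B(z)\mathbf 1,\qquad h=\mathbf 1_S+zA_{SS^c}\bar u,$$
$$U=(I-zA_{SS})^{-1},\qquad\Theta=z^2A_{SS^c}G^B(z)A_{S^cS},\qquad\tilde u=Uh .$$
Solving $u=\mathbf 1+zAu$ in blocks gives
$$u_{S^c}=\bar u+zG^B(z)A_{S^cS}\,u_S,\qquad(I-U\Theta)\,u_S=\tilde u. \tag{4.1}$$

**Step 2: the partition function on the tree is large.** Let $q$ be the $\lceil\delta|S^c|\rceil$-th largest of the numbers $|\bar u_y|$. At least a proportion $\delta$ of them are $\ge q$, and at most a proportion $\delta$ are $>q$. We have $\bar u_y=1$ whenever row $y$ of $B$ vanishes, and the proportion of such rows tends to $e^{-d}>\delta$. So $q\ge1$ with probability tending to one.

Let $\mathcal E=\{q\ge1,\ \Phi(B,z,\eta)\le2\eta\}$. Lemma 2.3, applied with $|S|$ isolated vertices, shows that for each fixed value of $|S|$,
$$\mathbb P(\mathcal E\mid\mathcal T)\ge\pi_n(\eta)-o(1).$$

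Since $U_{ov}=W_v$, we have
$$\tilde u_o=\sum_{v\in S}W_v+\sum_iX_i .$$
Here each outgoing edge $v\to y$ of weight $\xi$ contributes one term $X_i=W_v\,z\xi\,\bar u_y$. Given $\mathcal T$ and $B$, the $X_i$ form a Poisson process. On $\mathcal E$, its intensity $\Pi$ satisfies
$$\int\chi\Big(\frac w{16q}\Big)\,\Pi(\mathrm dw)\ge d\,\delta\,\mathbb E\chi(z\xi/16)\sum_{|v|=k}\chi(W_v).$$
Let $\mathcal H$ be the event that
$$|\tilde u_o|\ge4q\quad\text{and}\quad|\tilde u_o|\ge\tfrac14\max_i|X_i| .$$
Lemmas 4.1 and 4.2 give
$$\mathbb P(\mathcal E\cap\mathcal H)\ge c_1\theta\,\pi_n(\eta)-o(1). \tag{4.2}$$

**Step 3: the feedback is small.** Choose $\Lambda$, independent of $n$ and $\eta$, so that the following event $\mathcal K$ has probability at least $1-\delta$. The size of $S$ and the number of edges meeting $S$ are at most $\Lambda$, and $\Lambda^{-1}\le|z\xi_e|\le\Lambda$ on all these edges.

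Call $y\in S^c$ *exceptional* if $|G^B_{yy'}(z)|>\eta$ for the origin $y'$ of some incoming edge. The endpoints in $S^c$ are independent and uniform. Hence:

* the probability that $\mathcal E\cap\mathcal K$ holds and some outgoing edge ends at an exceptional vertex is at most $2\Lambda^2\eta$;
* by Markov's inequality, the probability that $\mathcal E\cap\mathcal K$ holds and more than $\delta n$ vertices are exceptional is at most $2\Lambda\eta/\delta$.

We work on $\mathcal E\cap\mathcal H\cap\mathcal K$, outside these two events. Below, $C$ depends only on $k$ and $\Lambda$. We have $\|U\|\le C$ and $\|\Theta\|\le C\eta$. Each $h_v$ equals $1$ plus a sum of at most $\Lambda$ terms $X_i/W_v$, and $1\le q\le|\tilde u_o|$. Therefore $\|\tilde u\|_\infty\le C|\tilde u_o|$. For small $\eta$, (4.1) now gives
$$|u_o-\tilde u_o|\le C\eta|\tilde u_o|,\qquad|u_y-\bar u_y|\le C\eta|\tilde u_o|\quad\text{for non-exceptional }y\in S^c .$$
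Take $\eta$ so small that $C\eta\le1/4$. Every non-exceptional $y$ with $|\bar u_y|\le q$ then satisfies
$$|u_y|\le\tfrac12|\tilde u_o|<\tfrac34|\tilde u_o|\le|u_o| .$$
Consequently, for large $n$,
$$\#\{y:|u_y|\ge|u_o|\}\le2\delta n+\Lambda\le3\delta n. \tag{4.3}$$

**Step 4: exchangeability.** For any vector $u$, at most $3\delta n$ vertices can play the role of $o$ in (4.3). The coordinates of $u$ are exchangeable, so (4.3) has probability at most $3\delta$. Combining this with (4.2) and Step 3, we obtain
$$c_1\theta\,\limsup_{n\to\infty}\pi_n(\eta)\le4\delta+2\Lambda^2\eta+2\Lambda\eta/\delta .$$
Let first $\eta\downarrow0$ and then $\delta\downarrow0$. ∎

## A Local insertions and normal families

*Proof of Lemma 2.3.* Let $X_n$ be the number of occurrences of $H$ in $A_n$. Write $e(H)$ for the number of edges of $H$ and $\kappa$ for its number of components.

A given injection is an occurrence with probability $(1+o(1))(d/n)^{e(H)}e^{-2ds}$. Thus $\mathbb EX_n\asymp n^\kappa$. Conditionally on this event, $A_n$ is distributed as the matrix obtained by inserting $H$ at those vertices. The only discrepancy arises when an edge of $H$ between two anchors is already present in the base matrix, which has probability $O(1/n)$.

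So, up to an error $o(1)$, the insertion procedure amounts to biasing the law of $A_n$ by $X_n/\mathbb EX_n$ and then choosing a uniform occurrence. It remains to show that $X_n/\mathbb EX_n\to1$ in $L^2$.

Pairs of injections with disjoint images contribute $(1+o(1))(\mathbb EX_n)^2$ to $\mathbb EX_n^2$. If two copies of $H$ overlap, their intersection is a non-empty forest, which has more vertices than edges. In their union, the number of vertices minus the number of edges is therefore at most $2\kappa-1$. Such pairs contribute $O(n^{2\kappa-1})$. ∎

*Proof of Lemma 2.4.* Suppose that the lemma fails, and take a sequence of counterexamples with $\eta\to0$. Along a subsequence, the same three indices are involved and their coefficients converge. Relabel the corresponding monomials as $\varphi_1,\varphi_2,\varphi_3$. Their limits are non-zero monomials of distinct degrees. We omit the sequence index, and put
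$$P_i=Q-\varphi_iR,\qquad f=R/Q .$$
By the Schwarz lemma, $|Q|\ge1/2$ on $\{|z|\le\rho_0/(4\Lambda)\}$. Thus $f\to0$ uniformly on this disc.

Consider the rational function
$$\Psi=\frac{(\varphi_2-\varphi_3)P_1}{(\varphi_1-\varphi_3)P_2},\qquad\text{for which}\qquad\Psi-1=\frac{(\varphi_2-\varphi_1)P_3}{(\varphi_1-\varphi_3)P_2}.$$
It takes each of the values $0,1,\infty$ at most $K+m$ times in $D$. Pass to a subsequence along which these points converge in $\overline D$. Let $D'$ be $D$ with their limits and the zeros of the limiting differences $\varphi_i-\varphi_j$ removed. Then $D'$ is connected, and $D\setminus D'$ is finite.

On each relatively compact subdomain of $D'$, the functions $\Psi$ eventually omit three values. By Montel's theorem [12], a further subsequence converges locally uniformly on $D'$, in the spherical metric, to a meromorphic function or to $\infty$. Near the origin, $P_1/P_2\to1$. By the identity theorem, the limit of $\Psi$ is therefore the limit of $(\varphi_2-\varphi_3)/(\varphi_1-\varphi_3)$ throughout $D'$.

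It follows that $g:=P_1/P_2\to1$ locally uniformly on $D'$. Hence
$$f=\frac{1-g}{\varphi_1-g\varphi_2}\longrightarrow0\quad\text{locally uniformly on }D' .$$
By dominated convergence, $\int_D\min(1,|f|)\,\mathrm d^2z\to0$.

Finally, choose a circle $|z|=\rho$ contained in $D'$, with $1/r'<\rho<1/r$. Eventually $|\varphi_1f|<1$ on this circle, so $P_1/Q=1-\varphi_1f$ has winding number zero along it. Thus $Q$ and $P_1$ have the same number of zeros inside the circle, and this number is at most $K$. Both conclusions of the lemma therefore hold far enough along the subsequence, which is a contradiction. ∎

## References

[1] M. Aizenman and S. Warzel. Resonant delocalization for random Schrödinger operators on tree graphs. *J. Eur. Math. Soc.* 15 (2013).

[2] J. D. Biggins. Chernoff's theorem in the branching random walk. *J. Appl. Probab.* 14 (1977).

[3] C. Bordenave, D. Chafaï and D. García-Zelada. Convergence of the spectral radius of a random matrix through its characteristic polynomial. *Probab. Theory Related Fields* 182 (2022).

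[4] C. Bordenave, S. Coste and R. R. Nadakuditi. Detection thresholds in very sparse matrix completion. *Found. Comput. Math.* 23 (2023).

[5] C. Bordenave, M. Lelarge and L. Massoulié. Nonbacktracking spectrum of random graphs: community detection and nonregular Ramanujan graphs. *Ann. Probab.* 46 (2018).

[6] J. Cook and B. Derrida. Lyapunov exponents of large, sparse random matrices and the problem of directed polymers with complex random weights. *J. Stat. Phys.* 61 (1990).

[7] S. Coste. Sparse matrices: convergence of the characteristic polynomial seen from infinity. *Electron. J. Probab.* 28 (2023).

[8] S. Coste and L. Stephan. A simpler spectral approach for clustering in directed networks. arXiv:2102.03188.

[9] B. Derrida, M. R. Evans and E. R. Speer. Mean field theory of directed polymers with random complex weights. *Comm. Math. Phys.* 156 (1993).

[10] P. Erdős. On a lemma of Littlewood and Offord. *Bull. Amer. Math. Soc.* 51 (1945).

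[11] L. Hartung and A. Klimovsky. The glassy phase of the complex branching Brownian motion energy model. *Electron. Commun. Probab.* 20 (2015).

[12] P. Montel. *Leçons sur les familles normales de fonctions analytiques et leurs applications.* Gauthier-Villars, 1927.

[13] F. L. Metz, I. Neri and T. Rogers. Spectral theory of sparse non-Hermitian random matrices. *J. Phys. A* 52 (2019).

[14] I. Neri and F. L. Metz. Eigenvalue outliers of non-Hermitian random matrices with a local tree structure. *Phys. Rev. Lett.* 117 (2016).

[15] A. Sah, J. Sahasrabudhe and M. Sawhney. The limiting spectral law for sparse iid matrices. arXiv:2310.17635.

[16] T. Tao and V. Vu, with an appendix by M. Krishnapur. Random matrices: universality of ESDs and the circular law. *Ann. Probab.* 38 (2010).

[17] B. von Bahr and C.-G. Esseen. Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$. *Ann. Math. Statist.* 36 (1965).
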